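\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title[Relative Mordell--Lang Plus Bogomolov]{Relative Mordell--Lang Plus Bogomolov for Degenerating Abelian Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a relative ``Mordell--Lang plus Bogomolov'' theorem for sections of a simple abelian scheme over a base of any dimension, under an explicit non-degeneracy condition at the singular fibers. Under this condition it contains the relative Bogomolov conjecture and Zhang's conjecture on regulators of specializations. The proof is by transcendence: near a singular fiber there is a period almost tangent to the section, and we extrapolate along it.
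\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\bar\QQ$. Let $\Gamma$ be a finitely generated group of points on an abelian variety with N\'eron--Tate height $\hat h$. Write $\Gamma'$ for its division group, and put
\[
\Gamma'_\epsilon:=\{\gamma+z:\gamma\in\Gamma',\ \hat h(z)<\epsilon\}.
\]
Poonen \cite{Poonen} and Zhang \cite{Zhang00} proved that for small $\epsilon$ this set is not Zariski dense in a subvariety, unless the subvariety is a coset. Ge \cite{Ge} made their theorem uniform, using the New Gap Principle of Gao--Ge--K\"uhne \cite{GGK}.

A uniform theorem bounds the number of exceptional points in each fiber of a family. A \emph{relative} theorem says that most fibers have none. Let $A\to S$ be an abelian scheme of relative dimension $g$ over a smooth irreducible quasi-projective variety of dimension $d\geq1$. Let $P$ be a section whose multiples are Zariski dense in $A$. The \emph{relative Bogomolov conjecture} of Dimitrov--Gao--Habegger \cite{DGH} predicts that if $d<g$, then
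\[
\{s\in S(\bar\QQ):\hat h(P(s))<\epsilon\}
\]
is not Zariski dense for some $\epsilon>0$. (Their statement is for subvarieties $X\subseteq A$; it takes this form after base change to $X$.) They showed that it implies the uniform Mordell--Lang theorem for curves. The conjecture goes back to Zhang \cite[\S4]{ZhangICM}. For a simple family over a curve with $g\geq2$, he predicted that the regulator of a group of sections is bounded below in all but finitely many fibers.

The statements with $\epsilon=0$ are well understood. Gao--Habegger \cite{GH} proved the relative Manin--Mumford conjecture. Barroero--Capuano--Ge--Tropeano \cite{BCGT} proved that specialization of a group of sections is injective on a dense open set, when every simple factor has maximal variation and dimension greater than $d$. For $\epsilon>0$, products of elliptic schemes were treated by DeMarco--Mavraki \cite{DM1,DM2} and K\"uhne \cite{Kuhne}. Their proofs compare measures coming from different factors, and so do not apply to a simple family.

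This paper treats simple families that degenerate. \emph{From now on $A\to S$ is principally polarized, and its geometric generic fiber is simple.} The polarization is harmless, since it can be arranged by an isogeny and a finite base change.

Suppose first that $S$ is a curve. Let $o$ be a boundary point at which $A$ has semiabelian reduction $G$, of toric rank $r$ with $0<r<g$. Choose an embedding $\bar\QQ\hookrightarrow\CC$. The quotient of $G(\CC)$ by its maximal compact subgroup is $\RR^r$. Every section has a multiple that specializes to $G$, so we get a homomorphism $A(S)\to\RR^r$. Let $\lambda$ be the product of these homomorphisms over all such points $o$ and all embeddings.

\begin{theorem}\label{thm_curves}
Let $S$ be a curve. Let $P_0,\ldots,P_\rho\in A(S)$ be such that $\lambda(P_0),\ldots,\lambda(P_\rho)$ are linearly independent over $\RR$. Let $\Gamma_s$ be generated by $P_1(s),\ldots,P_\rho(s)$. Then there is $\epsilon>0$ such that
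\[
\{s\in S(\bar\QQ):P_0(s)\in(\Gamma_s)'_\epsilon\}
\]
is finite.
\end{theorem}

For a general base, the hypothesis is that the Betti map keeps its maximal rank in the limit along a suitable boundary stratum. We call such a section \emph{non-degenerate at infinity}; see Definition \ref{def_nondeg}. The notion makes sense for real linear combinations of sections. Our main result is the following.

\begin{theorem}\label{thm_main}
Let $\Lambda\leq A(S)$ be finitely generated, and fix a norm $|\cdot|$ on $\Lambda_\RR:=\Lambda\otimes\RR$. Let $\mathcal C\subseteq\Lambda_\RR$ be a closed cone whose nonzero elements are non-degenerate at infinity. Let $h$ be a Weil height on a projective closure of $S$. Then there are $\epsilon>0$ and a dense Zariski open $U\subseteq S$ such that
\[
\hat h(P(s))\geq\epsilon|P|^2\max\{1,h(s)\}\qquad\text{for all }P\in\mathcal C,\ s\in U(\bar\QQ).
\]
\end{theorem}

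\begin{cor}\label{cor_main}
\begin{enumerate}
\item The relative Bogomolov conjecture holds for every section that is non-degenerate at infinity.
\item Suppose that every nontrivial real linear combination of $P_0,\ldots,P_\rho\in A(S)$ is non-degenerate at infinity. Then there is $\epsilon>0$ such that, for $s$ in a dense Zariski open set,
\[
P_0(s)\notin(\Gamma_s)'_{\epsilon\max\{1,h(s)\}}\quad\text{and}\quad
\det\big(\langle P_i(s),P_j(s)\rangle\big)\geq\epsilon\max\{1,h(s)\}^{\rho+1}.
\]
\end{enumerate}
\end{cor}

\begin{remark}
(1) The content of Theorem \ref{thm_main} is that there is no additive constant. Inequalities with such a constant, like Silverman's specialization theorem \cite{Silverman}, say nothing about parameters of bounded height.

(2) The hypothesis of Theorem \ref{thm_curves} is the non-vanishing of a determinant, and it can be met for all $g\geq2$ and all $\rho$. Let $\mathcal G$ be the universal semiabelian scheme over the rank one partial compactification of a fine moduli space. For $0\leq j\leq\rho$, choose a boundary point of the fiber power $\mathcal G^{\rho+1}$ with $j$-th coordinate $2\in\mathbb G_m$ and the other coordinates trivial. Any smooth irreducible curve through these points and through a point of a simple abelian fiber is an example.

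(3) We do not prove the relative Bogomolov conjecture in full. The cases left open are described in \S\ref{section_comments}.
\end{remark}

Here is the idea of the proof. If a section $Q$ of large degree has small height, then Siegel's lemma gives a section $F$ of a line bundle on $A$ that vanishes to high order along $Q$. Since $d<g$, we can make $F$ vary slowly along the base. Near a singular fiber some period $\varpi$ is almost tangent to $Q$, so $Q$ winds around it and returns close to the same Betti leaf many times. The returning points lie \emph{exactly} on a holomorphic disc, which also passes through the torsion translates $Q+\varpi/\ell$. The Schwarz lemma makes $F$ very small there. This happens on a set of parameters large enough for the product formula to force $F$ to vanish on these translates. After a bounded number of repetitions we contradict a zero estimate.

Extrapolation to division points of a period is classical in Baker's method. Amoroso--David \cite{AD} used extrapolation to torsion translates, by $p$-adic means, in the Bogomolov problem for tori. Positivity of the arithmetic intersection form on $\Lambda_\RR$ was studied for elliptic surfaces in \cite{DM2}. Our main tools are the adelic line bundles of Yuan--Zhang \cite{YZ} and Philippon's zero estimate \cite{Philippon}.

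\medskip
\begin{center}\textbf{Notations and Conventions}\end{center}
\medskip

\begin{tabular}{ll}
$K$ & a number field over which $S$, $A$ and $\Lambda$ are defined.\\
$d$, $g$ & the dimension of $S$ and the relative dimension of $A$.\\
$L$ & a symmetric rigidified line bundle, four times the polarization.\\
$\hat h$, $\langle\cdot,\cdot\rangle$ & the fiberwise N\'eron--Tate height and pairing of $L$, extended to $\otimes\,\RR$.\\
$\|\cdot\|_v$ & the canonical metric on $L$ at a place $v$ of $K$.\\
$L_Q$, $\omega_Q$ & the pullback $Q^*L$ and its curvature form on $S(\CC)$.\\
$k$, $r$ & the codimension and the toric rank of a cusp.
\end{tabular}

\medskip

\section{Technical Lemmas}

We begin with three elementary facts.

\begin{lemma}\label{lemma_period}
Let $\Pi\subseteq\RR^r$ be a subspace of dimension $k\geq1$, and let $0<\eta\leq1$. There is a primitive $\varpi\in\ZZ^r$ with $\dist(\varpi,\Pi)\leq\eta$ and $|\varpi|\leq c(r)\eta^{1-r/k}$.
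\end{lemma}
\begin{proof}
Take the product of a ball of radius $V$ in $\Pi$ and a ball of radius $\eta$ in $\Pi^\perp$. Its volume is a constant times $V^k\eta^{r-k}$. Apply Minkowski's theorem, and divide the resulting vector by the gcd of its coordinates.
\end{proof}

\begin{lemma}\label{lemma_dirichlet}
Let $\Phi\geq0$ be a homogeneous polynomial of degree $2d+2$ on $\Lambda_\RR$, and suppose $\Phi(P)=0$. Then there are integers $N\to\infty$ and elements $Q=Q_N\in\Lambda$ with $|Q-NP|\to0$ and $\Phi(Q)=o(N^{2d})$.
\end{lemma}
\begin{proof}
Dirichlet's theorem gives $N$ and $Q$ with $|Q-NP|\to0$. The gradient of $\Phi$ vanishes at its minimum $P$. Hence $\Phi(Q)=N^{2d+2}\Phi(Q/N)=O(N^{2d}|Q-NP|^2)$.
\end{proof}

\begin{lemma}\label{lemma_frame}
Consider a smooth hermitian holomorphic line bundle on the unit polydisc in $\CC^n$. Suppose that its curvature lies between $0$ and $T$ times the Euclidean form. Then on the closed polydisc of radius $1/2$ it has a holomorphic frame $e$ with $\big|\log\|e\|\big|\leq c(n)T$.
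\end{lemma}
\begin{proof}
By the Poincar\'e lemma, the curvature is $d\beta$ for a real $1$-form $\beta$ of size $O(T)$. The form $\beta^{0,1}$ is $\bar\partial$-closed. By the $L^2$ and interior estimates for $\bar\partial$, it equals $\bar\partial f$ with $f=O(T)$ on the polydisc of radius $3/4$. So the curvature has a potential of size $O(T)$ there. This differs from the potential of a given frame by the real part of a holomorphic function, which we absorb in the frame.
\end{proof}

\medskip

\section{Cusps}\label{section_cusps}

Fix an embedding $\bar\QQ\hookrightarrow\CC$. Locally on $S(\CC)$ we have $A=\CC^g/(\ZZ^g+\tau\ZZ^g)$. Let $z$ be the coordinate on $\CC^g$, and put
\[
b:=(\im\tau)^{-1}\im z,\qquad \nu:=dz-d\tau\cdot b.
\]
The curvature of the canonical metric on $L$ is a positive constant times the Betti form $\sqrt{-1}\,{}^t\nu\wedge(\im\tau)^{-1}\bar\nu$. For a section $P$ with logarithm $z_P$, the form $\nu_P:=P^*\nu$ does not depend on the choice of $z_P$, and it is additive in $P$. So $\nu_P$ is defined for $P\in\Lambda_\RR$.

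Let $o$ be a point of a normal crossing compactification of $S(\CC)$ at which $k\geq1$ boundary components meet. Assume that the local monodromy is unipotent. Choose local coordinates $(q,t)\in\CC^k\times\CC^{d-k}$ in which the boundary is $q_1\cdots q_k=0$, and write $q_i=e^{2\pi\sqrt{-1}w_i}$. By the nilpotent orbit theorem for $A$ and its sections (see \cite[\S2]{BHJ}), in a suitable symplectic basis
\begin{equation}\label{eq_orbit}
\tau=\sum_{i=1}^k w_iB_i+\tau_0(q,t),\qquad z_P=\sum_{i=1}^k w_im_i+z_0(q,t).
\end{equation}
Here $\tau_0$ and $z_0$ are holomorphic at $o$. The $B_i$ are positive semidefinite integer matrices supported on the upper left $r\times r$ block, and their sum is definite on that block. The lower right block of $\im\tau_0$, of size $g-r$, is positive definite. The $m_i$ lie in $\RR^r=\RR^r\times0\subseteq\CC^g$. We call these data a \emph{cusp} of codimension $k$ and toric rank $r$.

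Let $\tau^0,b^0,\nu^0_P$ be obtained from \eqref{eq_orbit} by replacing $\tau_0(q,t),z_0(q,t)$ with $\tau_0(0,t),z_0(0,t)$. We view $\nu_P$ and $\nu^0_P$ as $g\times d$ matrices in the coordinates $u=(w,t)$. The matrix $\nu_P^0$ depends only on $y=\im w$ and $t$, and it is rational in $y$.

\begin{defn}\label{def_nondeg}
An element $P\in\Lambda_\RR$ is \emph{non-degenerate at infinity} if, for some embedding $\bar\QQ\hookrightarrow\CC$, there is a cusp with $rd<kg$ at which $\nu_P^0$ has generic rank $d$.
\end{defn}

The first $k$ columns of $\nu^0_P$ are the vectors $m_i-B_ib^0$. \emph{They are real, and they lie in $\RR^r$.} This is the property of cusps that drives the proof. In particular the definition forces $k\leq r$, and hence $d<g$.

\begin{remark}\label{remark_examples}
Let $k=1$. After multiplying $P$ by an integer and changing the logarithm, we may take $m_1=0$. The limit of $P$ is then the class of $z_0(0,t)$ in the semiabelian variety $G_t=\CC^g/(\ZZ^g+\tau_0(0,t)(0\times\ZZ^{g-r}))$. The first column of $\nu_P^0$ vanishes exactly when $b^0\in0\times\RR^{g-r}$. This says that the limit has trivial image in the quotient of $G_t$ by its maximal compact subgroup. So over a curve, $\lambda(P)\neq0$ implies that $P$ is non-degenerate at infinity.

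Now let $k=r=1$ and $d<g$. As $y\to\infty$, the other columns of $\nu^0_P$, with the first row deleted, tend to the form $\nu$ of the abelian part of the limit. So $P$ is non-degenerate at infinity if its limit leaves the maximal compact subgroups and its abelian part has maximal Betti rank on the boundary divisor.
\end{remark}

\begin{lemma}\label{lemma_region}
Suppose that $\nu_P^0$ has generic rank $d$, and let $S'\subseteq S$ be a dense Zariski open set. There is $c>0$ such that for all large $Y$ there is a compact set $\mathcal K$ of points $u=(w,t)$ with the following properties. It has Lebesgue measure at least $1/c$, it maps injectively into $S'(\CC)$, and on it
\[
1/c\leq\im\tau\leq cY,\qquad |\nu_P-\nu_P^0|\leq e^{-Y},\qquad |\nu^0_P\,x|\geq Y^{-c}|x|\quad(x\in\CC^d).
\]
\end{lemma}
\begin{proof}
Some maximal minor of $\nu_P^0$ equals $R(y,t)/\det(\im\tau^0)^d$, where $R\neq0$ is a polynomial in $y$ with coefficients real analytic in $t$. Choose closed balls $\mathcal B\subseteq(1,\infty)^k$ and $\mathcal B'$, in the variables $y$ and $t$, such that the part of $R$ of top degree in $y$ has no zero on $\mathcal B\times\mathcal B'$. Consider the region
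\[
0<\re w_i<1,\qquad y\in Y\mathcal B,\qquad t\in\mathcal B'.
\]
The block form of \eqref{eq_orbit} gives the bounds on $\im\tau$. It also shows that $b$, $b^0$ and $\nu_P^0$ are bounded. The second estimate follows since $|q_i|\leq e^{-2\pi Y}$. The chosen minor is at least a constant times $Y^{-gd}$, which gives the third. The complement of $S'$ has measure zero, so we may take for $\mathcal K$ a large compact subset of the region that avoids it.
\end{proof}

\medskip

\section{Small Sections}\label{section_small}

We now shrink $S$, which does not affect Theorem \ref{thm_main}. The cusps are those of the original base, and they will be used only through Lemma \ref{lemma_region}.

We may assume that $S$ is closed in an affine space with coordinates $s_i$, and that global sections $x_0,\ldots,x_p$ of $L$ embed $A$ in $\mathbb P^p\times S$. We may also assume that $x_0$ does not vanish on the zero section, and that $g$ of the affine coordinates, centered at the zero section, are \'etale coordinates along it. These coordinates trivialize $\Lie(A/S)$.

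Fix a sufficiently large finite set $\mathfrak S$ of places of $K$, containing the archimedean ones. Put
\[
\gamma_v(s):=\log\max_i\{1,|s_i|_v\}+\begin{cases}1&v\in\mathfrak S,\\0&v\notin\mathfrak S.\end{cases}
\]
Let $f$ be a section of a product of pullbacks of $L$, on a scheme over $S$. We say that $f$ has \emph{weight at most $W$} if $\log\|f\|_v\leq W\gamma_v$ everywhere, for all $v$. The $x_i$ have finite weight, by the usual local estimates for Tate's limit in a family; cf.\ \cite{Silverman}. The sections $[m]^*x_i$ of $L^{m^2}$ satisfy the same bound, because $[m]^*L\cong L^{m^2}$ is an isometry.

\subsection{Intersection numbers}
We use the following results of Yuan--Zhang \cite[\S\S4.1, 5.1, 5.2, 6.1]{YZ}. The canonical metrics define a nef adelic line bundle $\bar L$ on $A$. For $Q\in\Lambda$, its pullback $\bar L_Q$ to $S$ is nef, is quadratic in $Q$, and has height function $\hat h(Q(s))$. A section of norm at most $1$ at all places is effective, and an effective integrable class has non-negative intersection with nef classes. Moreover:

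\begin{theorem}[{\cite[Theorem 5.2.2]{YZ}}]\label{thm_YZ}
Let $\bar E,\bar E'$ be nef adelic line bundles on $S$.
\begin{enumerate}
\item The logarithm of the number of sections of $T\bar E$ of norm at most $1$ at all places is $(\bar E^{d+1}+o(1))T^{d+1}/(d+1)!$ as $T\to\infty$.
\item If $\bar E^{d+1}>(d+1)\bar E^d\cdot\bar E'$, then $\bar E-\bar E'$ is big. In particular $h_{\bar E}\geq h_{\bar E'}$ on a dense Zariski open set.
\end{enumerate}
\end{theorem}

Let $\bar H$ be the trivial bundle on $S$ with $-\log\|1\|_v=\gamma_v$. It is $\mathcal O(1)$ with the Weil metric shifted by non-negative constants, so it is nef, and $h_{\bar H}\geq1$. The sections of $L_Q^a$ of weight at most $W$ are exactly the sections of $a\bar L_Q+W\bar H$ of norm at most $1$. Each number $\bar L_Q^i\cdot\bar H^{d+1-i}$ extends to a non-negative homogeneous polynomial of degree $2i$ in $Q\in\Lambda_\RR$. Put
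\[
\Phi(Q):=\bar L_Q^{d+1}.
\]

The next lemma plays the role of Liouville's inequality. Here and below, $\gamma$ and $\|\cdot\|$ without a subscript refer to the chosen complex embedding.

\begin{lemma}\label{lemma_liouville}
If $0\neq f\in H^0(S,L_Q^a)$ has weight at most $W$, then
\[
\int_{S(\CC)}(W\gamma-\log\|f\|)\,\omega_Q^d\leq a\Phi(Q)+W\bar L_Q^d\cdot\bar H.
\]
\end{lemma}
\begin{proof}
The divisor of $f$ is an effective adelic divisor in the class $a\bar L_Q+W\bar H$. Let $\chi$ be smooth with compact support and $0\leq\chi\leq W\gamma-\log\|f\|$, invariant under complex conjugation if the place is real. The divisor stays effective when we subtract $\chi$ from its Green function at this place. Intersecting with $\bar L_Q^d$ bounds $\int\chi\,\omega_Q^d$ by the right side. Now take the supremum over $\chi$.
\end{proof}

\subsection{Leading coefficients}
Let $F\in H^0(A,L^D\otimes L_Q^e)$, where $L_Q$ is pulled back from $S$. Let $R$ be a section of $A$ over a finite \'etale cover of $S$. Suppose that $F$ vanishes to order at least $i$ along $R$. Translate by $R$ and expand in our coordinates at the origin. The Taylor coefficients of order $i$ are then well-defined sections of $R^*L^D\otimes L_Q^e$.

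\begin{lemma}\label{lemma_cauchy}
Let $M\geq2$, $i\leq T$ and $D\leq2MT$. If $F$ has weight at most $W$, then its Taylor coefficients of order $i$ along $R$ have weight at most $W+cT\log M$. The constant $c$ depends only on $A\to S$ and the choices above.
\end{lemma}
\begin{proof}
We work in a single fiber $A_s$, at a point $x$.

Let $v$ be finite. Near the zero section, $A$ is defined by equations with coefficients in $\mathcal O(S)$, whose Jacobian in the remaining affine coordinates is a unit of $\mathcal O(S)$ along that section. By the implicit function theorem, our coordinates parametrize an open polydisc of radius $e^{-c\gamma_v(s)}$ in $A_s$. Its translate by $x$ lies in one residue class of the Raynaud uniformization, because a map from an affine space to a semiabelian variety is constant. On a residue class $L$ has a frame of constant canonical norm; see \cite[\S4]{Gubler}. Cauchy's inequality therefore costs at most $ci\gamma_v(s)$.

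Let $v$ be archimedean, and give $\Lie A_s$ the metric of the polarization. The pullback of $L^D$ under $\xi\mapsto x+\exp\xi$ has a frame whose logarithmic norm is $O(D|\xi|^2)$. Cauchy's inequality at radius $M^{-1/2}$ costs $O(T\log M)$. Our basis of $\Lie A_s$ has norm at most $e^{c\gamma_v(s)}$, since the Hodge metric has logarithmic singularities. Passing to this basis costs $O(T\gamma_v(s))$. As $\gamma_v\geq1$, the lemma follows.
\end{proof}

\medskip

\section{Positivity}\label{section_positivity}

This section proves the key statement.

\begin{prop}\label{prop_positive}
If $P\in\Lambda_\RR$ is non-degenerate at infinity, then $\Phi(P)>0$.
\end{prop}

Assume that $\Phi(P)=0$, and fix an embedding and a cusp as in Definition \ref{def_nondeg}. The constants $c$, and those implied by $\ll$, depend on these data but not on the parameters $M,N,T$ introduced next.

\subsection{Parameters}
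First choose a large square $M=m^2$. Put
\[
\delta:=\frac1{16g^4},\qquad n:=17g^5,\qquad J:=\lfloor M^{4g\delta}\rfloor,\qquad Y:=(\log M)^2,
\]
\[
\eta:=M^{-1/2}J^{-1},\qquad V:=c(r)\eta^{1-r/k}.
\]
Choose distinct primes $\ell_1,\ldots,\ell_n$ in $[M^\delta,2M^\delta]$. Choose a rational number $\kappa$ within a factor $2$ of $M^{1-g/d+1/(2d^2)}$. Since $d<g$, we have $\kappa\leq1$. The hypothesis $rd<kg$ gives $g/d-r/k\geq1/d^2$. Hence
\begin{equation}\label{eq_kappa}
\kappa J^2V^2\ll M^{r/k-g/d+1/(2d^2)}J^{2g}\ll1.
\end{equation}
Let $\mathcal K$ be given by Lemma \ref{lemma_region}.

Next take $N$ and $Q$ from Lemma \ref{lemma_dirichlet}, with $N$ large in terms of $M$. Note that $\nu_Q/N\to\nu_P$ uniformly near $\mathcal K$. So we may assume that
\begin{equation}\label{eq_Q}
\Phi(Q)\leq N^{2d}/M,\qquad \omega_Q^d\geq N^{2d}Y^{-c}\,du\ \text{ on }\mathcal K,
\end{equation}
where $du$ is Lebesgue measure. We have $\bar L_Q^i\cdot\bar H^{d+1-i}\ll N^{2i}$. Lemma \ref{lemma_liouville} with $f=1$ gives $\bar L_Q^d\cdot\bar H\gg N^{2d}Y^{-c}$.

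Finally let $T$ be sufficiently large and divisible in terms of $M$ and $N$. Put
\[
D:=(M+1)T,\qquad e:=\kappa T,\qquad T_j:=T-\frac{jT}{2n}\quad(0\leq j\leq n).
\]

\subsection{The auxiliary section}

\begin{lemma}\label{lemma_siegel}
There is a nonzero $F\in H^0(A,L^D\otimes L_Q^e)$, defined over $K$ and of weight $\ll T$, that vanishes to order at least $T$ along $Q$.
\end{lemma}
\begin{proof}
The $x_i$ and the $[m]^*x_i$ together embed the generic fiber in $\mathbb P^p\times\mathbb P^p$. For large $T$, the monomials of bidegree $(T,T)$ in them therefore span the sections of $L^D$ on that fiber. Choose among them a basis $(f_\alpha)$ over $K(S)$. It has at least $(MT)^g$ elements, each of weight $\ll T$.

Let $\mathcal F_0$ be the set of sums $\sum f_\alpha u_\alpha$, where each $u_\alpha\in H^0(S,L_Q^e)$ has weight at most $T$. Theorem \ref{thm_YZ}(1) gives
\[
\log\#\mathcal F_0\gg(MT)^g\,T^{d+1}\kappa^d\,\bar L_Q^d\cdot\bar H\gg T^{g+d+1}N^{2d}M^{d+1/(2d)}Y^{-c}.
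\]
Differences of elements of $\mathcal F_0$ have weight $\ll T$. By Lemma \ref{lemma_cauchy}, their leading coefficients along $Q$ lie in the set $\mathcal E$ of sections of $L_Q^{D+e}$ of weight at most $cT\log M$. Theorem \ref{thm_YZ}(1) and \eqref{eq_Q} give
\[
\log\#\mathcal E\ll T^{d+1}\big(M^{d+1}\Phi(Q)+M^dN^{2d}\log M\big)\ll T^{d+1}N^{2d}M^d\log M.
\]

Suppose that $\mathcal F_i\subseteq\mathcal F_0$ is nonempty, and that its differences vanish to order at least $i$ along $Q$. Fix $F_i\in\mathcal F_i$, and send $F\in\mathcal F_i$ to the Taylor coefficients of order $i$ of $F-F_i$. Let $\mathcal F_{i+1}$ be a largest fiber of this map. There are at most $T^g$ coefficients of order less than $T$. So $\#\mathcal F_T\geq\#\mathcal F_0/(\#\mathcal E)^{T^g}$, which exceeds $1$ when $M$ is large. Take the difference of two elements of $\mathcal F_T$.
\end{proof}

\subsection{A disc through the returning points}
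Let $S_1\to S$ be the Galois \'etale cover over $K$ that trivializes $A[\ell_1\cdots\ell_n]$. By a \emph{torsion section} we mean a section of this group over $S_1$. Fix a lift to $S_1(\CC)$ of the coordinate domain of $u$; this exists because the cover is \'etale over the original base. Each torsion section $\sigma$ then has a logarithm $z_\sigma=\alpha+\tau\beta$ with constant $\alpha,\beta\in\QQ^g$. In particular, for $\varpi\in\ZZ^r$ and $\ell\in\{\ell_1,\ldots,\ell_n\}$, the constant vector $\varpi/\ell$ defines a torsion section.

For $u\in\mathcal K$, let $\Pi(u)\subseteq\RR^r$ be the real span of the first $k$ columns of $\nu_P^0(u)$.

\begin{lemma}\label{lemma_schwarz}
Let $u_1\in\mathcal K$, and let $\varpi\in\ZZ^r$ satisfy $|\varpi|\leq V$ and $\dist(\varpi,\Pi(u_1))\leq\eta$. Let $\sigma$ be a torsion section and $0\leq a<\ell$. Suppose that $F$ vanishes to order at least $T'\leq T$ along $Q+\sigma$, and to order exactly $i<T'$ along $Q+\sigma+a\varpi/\ell$. Then each Taylor coefficient $\varphi$ of order $i$ along the latter section satisfies
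\[
\log\|\varphi(u_1)\|\leq cT(\log M)\gamma(u_1)-J(T'-i).
\]
\end{lemma}
\begin{proof}
Choose $x\in\RR^k\times0\subseteq\CC^d$ with $|\nu_P^0(u_1)x+\varpi|\leq\eta$. By Lemma \ref{lemma_region} we have $|x|\ll Y^cV$. Since $e^{-Y}$ is smaller than any fixed power of $1/M$, it follows that
\begin{equation}\label{eq_tangent}
|\nu_P(u_1)x+\varpi|\leq2\eta.
\end{equation}
On the polydisc $|\zeta|<8J$, $|\xi_1|,\ldots,|\xi_g|<2M^{-1/2}$, define a holomorphic map $Z$ to $A(\CC)$ by
\[
u=u_1+\Big(\zeta-\frac a\ell\Big)\frac xN,\qquad z=z_Q(u)+z_\sigma(u)+\zeta\varpi+\xi.
\]
Since $\varpi$ is a period, $Z(j,0)$ lies on $Q+\sigma$ for every integer $j$. The point $Z(a/\ell,0)$ is the value of $Q+\sigma+a\varpi/\ell$ at $u_1$.

We compute the curvature along $Z$. The section $\sigma$ contributes nothing to $\nu$, and we get
\[
Z^*\nu=\Big(\frac{\nu_Q(u)x}{N}+\varpi-\frac{\partial_x\tau}{N}(\im\tau)^{-1}\im(\zeta\varpi+\xi)\Big)d\zeta+d\xi.
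\]
Let $N\to\infty$ with $M$ fixed. Then $u\to u_1$, and the coefficient of $d\zeta$ tends to $\nu_P(u_1)x+\varpi$. Both limits are uniform in all the data. So for our large $N$, this coefficient has norm at most $3\eta$ by \eqref{eq_tangent}. Likewise $|\nu_Q(u)x/N|\ll V$ and $\gamma(u)\leq2\gamma(u_1)$. Since $(\im\tau)^{-1}$ is bounded, the curvature of $Z^*(L^D\otimes L_Q^e)$ is
\[
\ll(D\eta^2+eV^2)|d\zeta|^2+D|d\xi|^2\ll T\big(J^{-2}|d\zeta|^2+M|d\xi|^2\big).
\]
The last step uses \eqref{eq_kappa}.

By Lemma \ref{lemma_frame}, there is a frame of logarithmic norm $O(T)$ on the polydisc $|\zeta|\leq4J$, $|\xi_j|\leq M^{-1/2}$. Write $Z^*F=\sum_\alpha F_\alpha(\zeta)\xi^\alpha$ in this frame. For $|\alpha|=i$, Cauchy's inequality gives
\[
\log|F_\alpha(\zeta)|\leq cT(\log M)\gamma(u_1)\qquad(|\zeta|\leq4J).
\]
The section $F$ lies in the $T'$-th power of the ideal of $Q+\sigma$. So $Z^*F$ vanishes to total order at least $T'$ at $(j,0)$. Hence $F_\alpha$ has zeros of order at least $T'-i$ at $\zeta=1,\ldots,J$. Divide by $\prod_j(\zeta-j)^{T'-i}$ and apply the maximum principle. We obtain
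\[
|F_\alpha(a/\ell)|\leq3^{-J(T'-i)}\max_{|\zeta|=4J}|F_\alpha(\zeta)|.
\]
The numbers $F_\alpha(a/\ell)$ with $|\alpha|=i$ are the leading coefficients of $F$ at $Z(a/\ell,0)$ in the coordinates $\xi$. Our algebraic basis of the Lie algebra has Euclidean norm $\ll Y^{1/2}e^{c\gamma(u_1)}$. Passing to that basis only changes the constant $c$.
\end{proof}

\subsection{Extrapolation}

\begin{lemma}\label{lemma_extrapolation}
For $0\leq j\leq n$ there is a group $\Sigma_j$ of torsion sections, of order $\ell_1\cdots\ell_j$, such that $F$ vanishes to order at least $T_j$ along $Q+\sigma$ for all $\sigma\in\Sigma_j$.
\end{lemma}
\begin{proof}
Take $\Sigma_0=0$. Suppose that $\Sigma_{j-1}$ is constructed, and write $\ell=\ell_j$.

By Lemma \ref{lemma_period}, $\mathcal K$ is covered by the closed sets $\{u:\dist(\varpi,\Pi(u))\leq\eta\}$, where $\varpi\in\ZZ^r$ is primitive and $|\varpi|\leq V$. Group them by the class of $\varpi$ modulo $\ell$. For some class, their union $\mathcal W$ has Lebesgue measure $\gg\ell^{-g}$. This class defines a torsion section $\theta=\varpi/\ell$ of exact order $\ell$. Put $\Sigma_j:=\Sigma_{j-1}+\ZZ\theta$.

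Suppose that $F$ vanishes to exact order $i<T_j$ along $Q+\sigma+a\theta$, for some $\sigma\in\Sigma_{j-1}$ and $0\leq a<\ell$. Let $\varphi$ be a nonzero Taylor coefficient of order $i$. Let $G$ be the Galois group of $S_1/S$, and let $n_0=\ell_1\cdots\ell_n$. For every torsion section $\sigma'$ there are canonical isometries
\[
(Q+\sigma')^*L^{n_0^2}\cong(n_0Q)^*L\cong L_Q^{n_0^2}.
\]
Therefore
\[
f:=\prod_{\psi\in G}\psi(\varphi)^{n_0^2}
\]
is a nonzero section of $L_Q^{\mu(D+e)}$ on $S$, where $\mu=n_0^2\,\#G$. By Lemma \ref{lemma_cauchy}, each $\psi(\varphi)$ has weight at most $W:=cT\log M$. We take $c$ at least as large as the constant in Lemma \ref{lemma_schwarz}.

The stabilizer of $\theta$ has index at most $\ell^{2g}$ in $G$. If $\psi$ fixes $\theta$, then $\psi(\varphi)$ is a leading coefficient of $F$ along $Q+\psi(\sigma)+a\theta$. Since $F$ and $Q$ are defined over $K$, the section $F$ vanishes to order at least $T_{j-1}$ along $Q+\psi(\sigma)$. So Lemma \ref{lemma_schwarz} applies to $\psi(\varphi)$ at every point of $\mathcal W$. As $T_{j-1}-i\geq T/(2n)$, we find
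\[
\mu W\gamma-\log\|f\|\geq\mu\,\ell^{-2g}\frac{JT}{2n}\qquad\text{on }\mathcal W.
\]
The left side is non-negative everywhere. Lemma \ref{lemma_liouville} and \eqref{eq_Q} now give
\[
\ell^{-3g}JT\,N^{2d}Y^{-c}\ll(D+e)\Phi(Q)+W\bar L_Q^d\cdot\bar H\ll TN^{2d}\log M.
\]
But $\ell^{-3g}J\gg M^{g\delta}$, while $Y=(\log M)^2$. This is impossible for large $M$.
\end{proof}

\subsection{The zero estimate}
We need the following special case of \cite[Th\'eor\`eme 2.1]{Philippon}.

\begin{theorem}[Philippon]\label{thm_philippon}
Let $B$ be a simple complex abelian variety of dimension $g$, projectively normally embedded by $L$. Suppose that a nonzero section of $L^D$ vanishes to order greater than $gT'$ at every point of a coset of a finite subgroup $\Sigma$. Then $T'^{\,g}\,\#\Sigma\leq c(g)\deg_L(B)\,D^g$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop_positive}]
Embed an algebraic closure of $K(S)$ in $\CC$. Apply Theorem \ref{thm_philippon} to the restriction of $F$ to the geometric generic fiber, and to the coset $Q+\Sigma_n$. Since $T_n=T/2$, we get $\#\Sigma_n\ll M^g$. On the other hand $\#\Sigma_n\geq M^{n\delta}=M^{17g/16}$. For large $M$ this is a contradiction. So $\Phi(P)\neq0$.
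\end{proof}

\medskip

\section{Proof of Theorem \ref{thm_main}}

There is a constant $c_1\geq1$ such that for all $s\in S(\bar\QQ)$ and $P\in\Lambda_\RR$,
\begin{equation}\label{eq_upper}
\max\{1,h(s)\}\leq c_1h_{\bar H}(s),\qquad \hat h(P(s))^{1/2}\leq c_1|P|\,h_{\bar H}(s)^{1/2}.
\end{equation}
The first inequality is functoriality of heights. For the second, apply the Silverman--Tate estimate \cite{Silverman} to generators of $\Lambda$ and use the triangle inequality.

Let $P\in\mathcal C$ with $|P|=1$. By Proposition \ref{prop_positive}, there is a rational $\alpha>0$ such that
\[
\Phi(P')>(d+1)\,\alpha^2\,\bar L_{P'}^d\cdot\bar H
\]
for $P'=P$. By continuity this holds for all $P'$ near $P$. Choose such a $P'\in\Lambda\otimes\QQ$ with $|P'-P|<\alpha/(4c_1)$. Theorem \ref{thm_YZ}(2) gives a dense open $U_P\subseteq S$ on which $\hat h(P'(s))\geq\alpha^2h_{\bar H}(s)$. By \eqref{eq_upper} and the triangle inequality,
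\[
\hat h(P''(s))\geq\frac{\alpha^2}{4}h_{\bar H}(s)\qquad\text{whenever }|P''-P|<\frac{\alpha}{4c_1},\ s\in U_P(\bar\QQ).
\]
The unit sphere of $\mathcal C$ is compact, so finitely many of these balls cover it. Let $U$ be the intersection of the corresponding sets $U_P$. The theorem follows by homogeneity. \qed

\begin{proof}[Proof of Corollary \ref{cor_main} and Theorem \ref{thm_curves}]
For (1), take $\Lambda=\ZZ P$. For (2), let $\Lambda$ be generated by the $P_i$. They are linearly independent, since $0$ is not non-degenerate at infinity. Declare them orthonormal and take $\mathcal C=\Lambda_\RR$.

For $s\in U(\bar\QQ)$, Theorem \ref{thm_main} says that every eigenvalue of the matrix $(\langle P_i(s),P_j(s)\rangle)$ is at least $\epsilon\max\{1,h(s)\}$. This bounds the determinant, after decreasing $\epsilon$. Modulo torsion, an element of $\Gamma_s'$ has the form $\sum_{i\geq1}a_iP_i(s)$ with $a_i\in\QQ$. Since $|P_0-\sum a_iP_i|\geq1$, the other assertion follows too.

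Theorem \ref{thm_curves} is the case $d=1$ of (2), by Remark \ref{remark_examples}.
\end{proof}

\medskip

\section{Further comments}\label{section_comments}

Simplicity of the generic fiber was used only in the zero estimate, and it cannot just be dropped. Let $E$ be an elliptic scheme over a curve, and let $B$ be a constant abelian variety. A section of $E\times B$ that lies in $E$ can be non-degenerate at infinity. It still has infinitely many torsion values.

The inequality $rd<kg$ was used only in \eqref{eq_kappa}. It says that the vanishing cycles approximate the tangent space of the section better than the periods of a general lattice would. Over a curve it excludes exactly the totally degenerate fibers, where the two exponents are equal. Over a complete base there are no cusps. Our method says nothing in these two situations. Nor does it treat a section over a curve whose limits all lie in maximal compact subgroups.

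Finally, the constant $\epsilon$ in Theorem \ref{thm_main} depends on the family and on $\Lambda$. In view of \cite{Ge}, it is natural to ask whether it can be bounded below in terms of dimensions, degrees and rank alone.

\end{document}
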